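\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Mix}{Mix}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\title{The Hausdorff dimension of mixing for flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
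We study smooth area preserving flows, with nondegenerate fixed points and no saddle connections, on a closed surface of any genus $g\geq2$. We prove that
a) the interval exchanges that are return maps of mixing flows form a set of Hausdorff codimension exactly $1/2$,
b) on almost every translation surface with simple zeroes, the directions that carry a mixing flow form a set of dimension $1/2$, and
c) the Teichm\"uller geodesic of a mixing flow diverges on average.
The first result answers a question of Chaika and Wright.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented surface of genus $g\geq2$. By a \emph{smooth flow} we mean a $C^\infty$ flow $\varphi_t$ on $M$ that preserves a smooth area form $\Omega$ and whose fixed points are nondegenerate saddles. (Any other nondegenerate fixed point is a center, which prevents ergodicity.) Contracting $\Omega$ with the velocity field gives a closed $1$-form, the \emph{flux}. If there are no saddle connections, the first return map to an open transverse arc, parametrized by flux, is an interval exchange $T_{\lambda,\pi}$. Here $\pi$ is an irreducible permutation of $d$ letters and $\lambda\in\R_+^d$. The suspensions of $\pi$ are translation surfaces of genus $g$ with simple zeroes, possibly with marked regular points. We call a permutation with this property \emph{principal of genus $g$}.

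Let $\cH$ be the stratum of translation surfaces of genus $g$ with simple zeroes, and let $g_t$ be the Teichm\"uller flow. A smooth flow \emph{lies over} $X\in\cH$ if there is a homeomorphism $M\to X$ that takes the saddles to the zeroes, is a diffeomorphism elsewhere, takes orbits to upward vertical lines, and takes the flux to a constant multiple of $dx$. Smooth flows lie over every $X\in\cH$. A smooth flow without saddle connections lies over each suspension of its return map, since the two foliations are assembled from flow boxes in the same way.

Kochergin \cite{Ko75} found mixing flows with degenerate saddles. Whether nondegenerate saddles allow mixing was asked by Katok, Sinai and Stepin in 1975; see \cite{CW} for the history. The obstacle is that the two sides of a saddle shear nearby orbits in opposite directions and by equal amounts. Scheglov \cite{Sch} in genus two, and Ulcigrai \cite{Ul} in every genus, proved that almost no smooth flow is mixing. Chaika and Wright \cite{CW} then constructed a mixing example in genus five. In the second open problem of their paper they ask, for each genus, for the Hausdorff dimension of the set of interval exchanges that come from mixing flows. We know of no published bound for this dimension.

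Let $\Mix(\pi)\subset\R_+^d$ be the set of $\lambda$ such that $T_{\lambda,\pi}$ is a first return map of a mixing smooth flow on $M$ without saddle connections. Our main result is the following.

\begin{thm}\label{thm:iet}
Let $g\geq2$ and let $\pi$ be a principal permutation of genus $g$ on $d$ letters. Then $\Mix(\pi)$ has Hausdorff dimension $d-\frac12$. So does its intersection with any nonempty open subset of $\R^d_+$.
\end{thm}

For $X\in\cH$ let $\Mix(X)$ be the set of directions without saddle connections such that, once the direction is rotated to the vertical, a mixing smooth flow lies over the surface.

\begin{thm}\label{thm:directions}
For every $X\in\cH$ the set $\Mix(X)$ has Hausdorff dimension at most $\frac12$. For almost every $X\in\cH$ it meets every open arc of directions in a set of dimension $\frac12$.
\end{thm}

The upper bounds come from a necessary condition for mixing. The geodesic $g_tX$ \emph{diverges on average} if, for each compact $K\subset\cH$, the proportion of $t\in[0,T]$ with $g_tX\in K$ tends to $0$ as $T\to\infty$.

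\begin{thm}\label{thm:criterion}
If a mixing smooth flow lies over $X$, then $g_tX$ diverges on average.
\end{thm}

\begin{rem}
The least possible $d$ is $4g-3$. For this $d$, and with total length normalized to $1$, the dimension in Theorem~\ref{thm:iet} is $4g-\frac92$.
\end{rem}

\begin{rem}
The flows that give the lower bound have different eigenvalues at two specified saddles, and are otherwise arbitrary flows over the surfaces we construct. We do not determine the dimension under the extra requirement that all saddles have the same eigenvalues.
\end{rem}

\begin{rem}
Theorem~\ref{thm:criterion} contains the theorem of \cite{Ul} on smooth flows. As in that paper, we bound the shear and then apply the argument of Katok \cite{Ka} and Kochergin \cite{Ko76}. The new point is that a positive upper frequency of visits to a compact set is enough for the bound.
\end{rem}

The lower bound uses an idea of Chaika, Masur and Wolf \cite{CMW}. They follow the examples of Veech \cite{Ve69} along the Teichm\"uller geodesic, through a sequence of splittings into two pieces joined by a short slit. They make the pieces unequal, and detect the loss of symmetry with hyperbolic lengths, which depend logarithmically on the flat data. We do this with shear in place of hyperbolic length. Each slit is obtained from the previous one by twisting $b$ times around an annulus that has unequal lengths in the two pieces. Such a twist adds shear of order $\log b$ to one piece, and the opposite amount to the other. The pieces exchange area quickly enough for ergodicity, and slowly enough for the shear to accumulate.

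Slow exchange across a slit is also used in \cite{CW}, where the asymmetry comes from an additional singularity. The twist is that of Cheung and Masur \cite{CheM}. Trees of slits of dimension $\frac12$ go back to Cheung \cite{Che}, and Wei \cite{Wei1,Wei2} has combined such trees with effective equidistribution to study nonergodic directions on typical surfaces. The passage from directions to interval exchanges by slicing follows \cite{AC,ChM}.

Section~\ref{sec:slits} gives the construction and two more precise theorems. Section~\ref{sec:shear} reduces mixing to the growth of the integrals of one function along vertical lines. Section~\ref{sec:flow} relates such integrals to the Teichm\"uller flow, and Section~\ref{sec:upper} deduces Theorem~\ref{thm:criterion}. In Section~\ref{sec:count} we count twists. In Section~\ref{sec:final} we compute the shear and finish the proofs.

\begin{notation}
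\emph{Constants.} The letters $c,C$ denote positive constants that may change from line to line. They may depend on the surface, the flow and other fixed choices, but not on the index $n$ or the time. We write $f\asymp h$ if $c\leq f/h\leq C$, and $f\sim h$ if $f/h\to1$.
\end{notation}

\begin{notation}
\emph{Flat geometry.} We set
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad (x,y)\times(x',y')=xy'-x'y.$$
The \emph{coslope} of $(x,y)$ is $x/y$. The upward vertical segment of length $\ell$ starting at $z$ is $\gamma(z,\ell)$. Areas are not normalized, and strata carry Lebesgue measure in period coordinates. The strata we use are connected \cite{KZ}. On their unit area loci the induced measure is finite and $g_t$ is mixing \cite{Ma82,Ve82,AGY}. The eigenvalues of a smooth flow at a saddle $p$ are written $\pm1/c_p$, with $c_p>0$.
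\end{notation}

\section{The slit construction}\label{sec:slits}

\subsection{Twists}
Let $\cH^-$ be the stratum of surfaces of genus $g-1$ with simple zeroes and one marked regular point. Let $\cH^+$ be the space of flat tori with a marked point. For $g=2$ these coincide.

Let $Z=(Y^-,Y^+)\in\cH^-\times\cH^+$ and $w\in\R^2$. Suppose that on each $Y^\pm$ the segment with holonomy $w$ from the marked point is embedded and misses the zeroes. Cutting along the two segments and regluing crosswise gives a surface $X(Z,w)\in\cH$. The \emph{slit} is the resulting pair of saddle connections. They run from a zero $p_1$ to a zero $p_2$. We regard $Y^\pm$ both as closed surfaces and as subsets of $X(Z,w)$. The periods of $Y^\pm$, together with $w$, are period coordinates on $\cH$.

\begin{defin}
A vector $v$ is an \emph{$a$-core} of $Y\in\cH^\pm$ if it is the holonomy of a simple closed geodesic through the marked point, and this geodesic lies in an embedded flat cylinder with area greater than $a$ on each side of it.
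\end{defin}

If $v,v'$ are $a$-cores and $v'\neq\pm v$, then each geodesic crosses the cylinder of the other. Hence
\begin{equation}\label{eq:cores}
|v\times v'|\geq2a.
\end{equation}

\begin{lem}\label{lem:twist}
Let $v_\pm$ be $a$-cores of $Y^\pm$, let $b$ be a positive integer, and put $w'=w+b(v_-+v_+)$. Assume $0<w\times v_\pm<a$ and $w'\times v_\pm>0$. In each $Y^\pm$, replace the parallelogram spanned at the marked point by $w$ and $v_\pm$ with the one spanned by $w'$ and $v_\pm$. If $\hat Z$ is the resulting pair, then $X(Z,w)=X(\hat Z,w')$.
\end{lem}

\begin{proof}
In $X(Z,w)$ the two old parallelograms are glued along their $w$-sides to form an annulus. Let $\Lambda$ be the periodic broken line in the plane whose edges are alternately $v_-$ and $v_+$. The universal cover of the annulus is the strip between $\Lambda$ and $\Lambda+w$. By periodicity $\Lambda+w=\Lambda+w'$. Since $w'\times v_\pm>0$, the segments with holonomy $w'$ from the vertices of $\Lambda$ cut this strip into copies of the two new parallelograms, in alternating order. Nothing changes outside the annulus.
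\end{proof}

We call this annulus the \emph{twisting annulus}. The operation $Z\mapsto\hat Z$ is reversible and commutes with $SL_2(\R)$. It changes the areas of $Y^\pm$ by $b|v_-\times v_+|$ in absolute value. In period coordinates it fixes $v_\pm$ and adds multiples of $v_-+v_+$ to the other periods, so it preserves Lebesgue measure.

\subsection{Chains}
Fix $a\in(0,\frac1{10})$ such that some unit area surface in $\cH^-$ has a $2a$-core. Put $I_-=(1,2)$ and $I_+=(4,5)$. Let $\cW^\pm\subset\cH^\pm$ be the open set of surfaces that have a $2a$-core in $(-1,1)\times I_\pm$. A \emph{target} is a pair of open sets $\cO^\pm$ with compact closure in $\cW^\pm$, each containing a unit area surface $Y_*^\pm$ with a $2a$-core in $\{0\}\times I_\pm$.

We use the parameters
$$\ep_n=n^{-1/2},\qquad b_n=\lceil\exp(n^{7/4})\rceil,\qquad \eta_n=b_n^{-2},\qquad S_n=\exp(n^2).$$
The index $n$ is always at least $n_0$, a large integer depending on the target.

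\begin{defin}\label{def:twist}
An \emph{$n$-twist} of $Z=(Y^-,Y^+)$ is a pair of $2a$-cores $v_\pm$ of $Y^\pm$, with vertical components in $I_\pm$, such that
\begin{enumerate}
\item $|v_-\times v_+|\leq\eta_n$;
\item the coslope $\xi$ of $v=v_-+v_+$ lies in $[S_n,2S_n]$;
\item $u_{-\xi}Y^\pm\in\cO^\pm$.
\end{enumerate}
\end{defin}

Given an $n$-twist, Lemma~\ref{lem:twist} applies with $w=(\ep_n,0)$ and $b=b_n$. Write $v=(x,y)$ and define a matrix $B$ by
\begin{equation}\label{eq:B}
Bw'=(\ep_{n+1},0),\qquad Bv=(x',y')=\Big(x-\lfloor x\rfloor,\ \frac{\ep_n}{\ep_{n+1}}\,y\Big).
\end{equation}
Since $w'\times v=\ep_ny$, we have $B\in SL_2(\R)$. We call $B\hat Z$ the \emph{child} of $Z$ given by the twist.

A \emph{chain} is a sequence $(Z_n)_{n\geq n_0}$ together with an $n$-twist of each $Z_n$ whose child is $Z_{n+1}$. Put $X_n=X(Z_n,(\ep_n,0))$. Then $X_{n+1}=B_nX_n$, where $B_n$ is the matrix of the $n$th twist. Thus a chain is a sequence of splittings of one surface, each seen in its own coordinates. All of its slits join the same two zeroes $p_1,p_2$.

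\begin{lem}\label{lem:mobius}
Let $J_n=[S_n,2S_n+1]$ and let $B$ be the matrix of an $n$-twist with coslope $\xi$. For $\xi'\in J_{n+1}$ we have $B^{-1}(\xi',1)=k(\xi')\,(f(\xi'),1)$, where
$$\xi\leq f(\xi')\leq\xi+\frac{\ep_n}{b_n},\qquad f'=k^{-2},\qquad k\asymp\frac{b_nS_{n+1}}{\ep_n}.$$
\end{lem}

\begin{proof}
Put $\zeta=(y'\xi'-x')/\ep_{n+1}\asymp S_{n+1}/\ep_n$. By \eqref{eq:B},
$$y'B^{-1}(\xi',1)=v+\zeta w'=(1+b_n\zeta)v+(\zeta\ep_n,0).$$
So $k=(1+b_n\zeta)\ep_{n+1}/\ep_n$ and $f=\xi+\ep_n\zeta/(y(1+b_n\zeta))$. The claims follow.
\end{proof}

The maps $f_n:J_{n+1}\to J_n$ of a chain are therefore strong contractions, and there is a unique sequence $\xi_n\in J_n$ with $\xi_n=f_n(\xi_{n+1})$. The \emph{direction of the chain} is the direction of coslope $\xi_{n_0}$ on $X_{n_0}$. The \emph{surface of the chain} is $X=u_{-\xi_{n_0}}X_{n_0}$, on which this direction is vertical.

The lower bounds in the introduction will follow from two statements.

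\begin{thm}\label{thm:count}
For any target and any sufficiently large $n_0$, there is a positive measure set of $Z$ for which the directions of the chains with $Z_{n_0}=Z$ form a set of Hausdorff dimension at least $\frac12$.
\end{thm}

\begin{thm}\label{thm:mixing}
There is a target with the following property. The surface $X$ of any chain has no vertical saddle connection, and every smooth flow over $X$ with $c_{p_1}\neq c_{p_2}$ is mixing.
\end{thm}

\section{Shearing}\label{sec:shear}

Let $\varphi_t$ lie over $X\in\cH$. We identify $M$ with $X$ and scale $\Omega$ so that the flux is $\pm dx$. Away from the zeroes, the invariant measure is $\vartheta\,dx\,dy$ and the velocity is $\vartheta^{-1}\partial_y$, for a smooth function $\vartheta>0$. The time needed to travel along a vertical segment $\gamma$ is $\int_\gamma\vartheta$.

By the Morse lemma there are coordinates near a saddle $p$ in which the flux is $d(uv)$. If the area density in these coordinates is $\rho(u,v)$, the velocity is $\pm\rho^{-1}(u\partial_u-v\partial_v)$, so $c_p=\rho(0,0)$. Conversely, $dx$ is a smooth closed form with nondegenerate zeroes on the Riemann surface $X$. Its dual with respect to any smooth area form generates a smooth flow over $X$. So \emph{the numbers $c_p$ can be prescribed arbitrarily}.

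Fix a small $r_0>0$. At each zero $p$, around each of the two incoming vertical separatrices, take the \emph{box} $|x|<r_0$, $-r_0\leq y<0$, in flat coordinates centered at $p$. The top sides of these two boxes consist of the four horizontal \emph{prongs} at $p$, two pointing left and two pointing right. Define
$$G=-\frac{c_p}{r_0x}\ \text{ on the boxes at }p,\qquad G=0\ \text{ outside the boxes}.$$
Let $K_\delta$ be the set of points at distance at least $\delta$ from the zeroes at which $|G|\leq1/\delta$. The area of its complement tends to $0$ with $\delta$. We write $z+h$ for the horizontal translate of $z$ by a small amount $h$.

\begin{lem}\label{lem:time}
Let $\gamma$ be a vertical segment that misses the zeroes and has both ends in $K_\delta$. Let $\Theta(h)$ be the travel time along $\gamma+h$. Then
$$\Big|\Theta'(0)-\int_\gamma G\Big|\leq C\int_\gamma(1+|G|^{1/2})+C_\delta,\qquad|\Theta''(0)|\leq C\int_\gamma(1+G^2)+C_\delta.$$
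\end{lem}

\begin{proof}
In Morse coordinates, the time to cross a small square $[0,r]^2$ along $uv=h$ is
$$\int_{\sqrt h}^{r}\big(\rho(u,h/u)+\rho(h/u,u)\big)\frac{du}u.$$
Its derivative is $-\rho(\sqrt h,\sqrt h)/h+O(h^{-1/2})=-c_p/h+O(h^{-1/2})$. Its second derivative is $O(h^{-2})$. The other quadrants are the same.

Call a vertical segment from $(x,-r_0)$ to $(x,r_0)$ through a box a \emph{passage}. Since $|uv|=|x|$, the travel time of a passage has $x$-derivative $-c_p/x+O(|x|^{-1/2})$ and second derivative $O(x^{-2})$. The integral of $G$ over it is $-c_p/x$. Outside the passages, $G=0$ and the derivatives of $\vartheta$ are bounded. An incomplete passage at an end of $\gamma$ can be completed or discarded, by adding or removing a segment on which $G$ and the derivatives of $\vartheta$ are bounded in terms of $\delta$. Summing these contributions proves the lemma.
\end{proof}

Note that $|G|^{1/2}$ is integrable. The next statement is a version of Kochergin's mechanism for mixing \cite{Ko75}.

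\begin{prop}\label{prop:mix}
Suppose that the vertical flow of $X$ is ergodic for area, and that for each $D>1$
$$\inf_{t/D\leq\ell\leq Dt}\ \frac1\ell\Big|\int_{\gamma(z,\ell)}G\Big|\longrightarrow\infty\quad\text{in measure as }t\to\infty.$$
Then $\varphi_t$ is mixing.
\end{prop}

\begin{proof}
Let $\psi$ be continuous with $\int\psi\,\Omega=0$. Let $\chi$ be continuous and compactly supported in an open embedded rectangle $Q$ whose closure misses the zeroes. It is enough to show that $\int\chi\cdot\psi\circ\varphi_t\,\Omega\to0$.

Fix $\ep>0$. The flow $\varphi_t$ is ergodic. So there are $L>0$ and a set $E$, whose complement has measure less than $\ep$, such that for $z\in E$ the averages of $\psi(\varphi_sz)$ over $[0,L]$ and over $[-L,0]$ are at most $\ep$ in absolute value.

Let $\gamma$ be the orbit from $z$ to $\varphi_tz$. By the ergodic theorem its flat length divided by $t$ converges almost everywhere to a positive constant. For fixed $D$, the set of $z$ for which $\gamma(z,Dt)$ meets $\{|G|>Ht\}$ has area $O(1/H)$. Also $\int_{\{|G|\leq Ht\}}G^2=O(Ht)$. We apply Markov's inequality, the hypothesis and Lemma~\ref{lem:time}. They give constants $\delta,H$ and a function $\omega(t)\to\infty$ such that, for large $t$ and all $z$ outside a set of measure $2\ep$,
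$$z\in K_\delta,\quad\varphi_tz\in K_\delta\cap E,\quad\sup_\gamma|G|\leq Ht,\quad\int_\gamma(1+G^2)\leq Ht^2,\quad|\sigma|\geq\omega(t)t,$$
where $\sigma=\Theta'(0)$. Call these points \emph{good}.

Let $z$ be good. There is $c>0$, depending on $H$, such that for $|h|\leq c/t$ the segment $\gamma+h$ misses the zeroes and has its ends in $K_{\delta/2}$, and $|G(\cdot+h)|\leq2|G|+C$ along $\gamma$. Hence $\Theta''(h)=O(t^2)$ for these $h$. For $0\leq h\leq L/|\sigma|$ we get $\Theta(h)=t+\sigma h+o(1)$, so
$$\varphi_t(z+h)=\varphi_{-\sigma h+o(1)}(\varphi_tz+h),$$
uniformly in the good point $z$. By uniform continuity, the average of $\psi\circ\varphi_t$ over the horizontal interval $[z,z+L/|\sigma|)$ is at most $\ep+o(1)$ in absolute value.

The lengths of these intervals tend to $0$ uniformly, and for fixed $t$ they are bounded below. On each horizontal line of $Q$ take a compact set that contains all the good points except for a set of length $\ep$, and no other points. Cover it by finitely many disjoint intervals of the above kind, always starting at the leftmost point not yet covered. On each interval $\chi\vartheta$ is constant up to $o(1)$. Integrating over the lines gives $|\int\chi\cdot\psi\circ\varphi_t\,\Omega|\leq C\ep+o(1)$, with $C$ independent of $\ep$.
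\end{proof}

\section{Teichm\"uller flow}\label{sec:flow}

\subsection{Vertical averages}
In this subsection a function $F$ on a translation surface is assumed to be $C^1$ up to the boundary on each piece of a finite partition into polygons. Let $\Var F=\int|\partial_xF|$ be its horizontal variation, including the jumps across edges. Let $N_\ell(F)$ be the least number such that
$$\Big|\int_\gamma F\Big|\leq\ell\,N_\ell(F)$$
for all segments $\gamma$ of length at most $\ell$ on almost every vertical line. Cutting segments into pieces shows that
\begin{equation}\label{eq:monotone}
N_{\ell'}(F)\leq2N_\ell(F)\qquad(\ell'\geq\ell).
\end{equation}

\begin{lem}\label{lem:contract}
Let $Y_0$ be a translation surface whose vertical flow is uniquely ergodic and has no saddle connection. For each $\delta>0$ there are a relatively compact neighborhood $\cU$ of $Y_0$ in its stratum and a number $R>1$ with the following property. If $g_tY\in\cU$, $\int_YF=0$ and $\ell\geq Re^t$, then
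$$N_\ell(F)\leq\delta\big(N_{e^t}(F)+e^{-t}\Var F\big).$$
\end{lem}

\begin{proof}
By rescaling we may take $t=0$. Identify surfaces near $Y_0$ with $Y_0$ by piecewise affine maps close to isometries. Suppose $Y_k\to Y_0$, and let $\gamma_k\subset Y_k$ be vertical segments with lengths tending to infinity. They spend a proportion $O(r)$ of their length within distance $r$ of the singular points. So any limit of their normalized length measures is an invariant probability measure for the vertical flow of $Y_0$, and is therefore normalized area.

Fix a short horizontal segment $J$ away from the singular points of $Y_0$. On nearby surfaces use the horizontal segment of the same length at the corresponding point. By the previous paragraph, near $Y_0$ every vertical line meets $J$, and the return times lie between two positive constants. Moreover, given $\delta'>0$, there are $\cU$ and $R'$ such that on $Y\in\cU$ any vertical segment of length at least $R'$ meets $J$ in a set of discrepancy at most $\delta'$.

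For $x\in J$ let $\hat F(x)$ be the integral of $F$ from $x$ to its first return. Then $\int_J\hat F=0$ and $|\hat F|\leq CN_1(F)$. The return map has a bounded number of rectangles. So the total variation of $\hat F$ is at most $\Var F+CN_1(F)$, where $C$ does not depend on $\delta'$. By Koksma's inequality, a segment $\gamma$ of length $|\gamma|\geq R'$ satisfies
$$\Big|\int_\gamma F\Big|\leq C\delta'|\gamma|\big(\Var F+N_1(F)\big)+CN_1(F).$$
For shorter segments the integral is at most $(R'+1)N_1(F)$. Choose $\delta'$ small and then $R$ large.
\end{proof}

Let $G^t$ be equal to $G$ on the parts $|x|>e^{-t}$ of the boxes, and to $0$ elsewhere. Since $G$ is odd in $x$,
\begin{equation}\label{eq:Gt}
\int_XG^t=0,\qquad\Var G^t\leq Ce^t.
\end{equation}
Say that $X$ has \emph{bounded crossings} along a set of times if, at each such time $t$, two nonparallel straight segments of length at most $1$ on $g_tX$ meet at most $C$ times. This holds for the times at which $g_tX$ lies in a given compact set.

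\begin{lem}\label{lem:new}
Along such a set of times, $N_{e^t}(G^t-G^s)\leq C(t-s+1)$ for $0\leq s\leq t$.
\end{lem}

\begin{proof}
Let $r\geq e^{-t}$. A vertical segment of length at most $e^t$ passes at most $Cre^t$ times through the part $r<|x|\leq2r$ of a box. Each pass contributes $O(1/r)$. Now sum over $O(t-s+1)$ dyadic values of $r$.
\end{proof}

\subsection{The choice of target}\label{sec:target}
Fix unit area surfaces $Y_0^\pm\in\cH^\pm$ that satisfy the hypothesis of Lemma~\ref{lem:contract}. On $\cW^\pm$, and also near $Y_0^\pm$, the marked point is the center of an embedded flat disc of definite radius. If the slit is short, a straight segment that leaves it must leave this disc before meeting it again. So there is a constant $C_0$ with the following property. If $Y^\pm$ lies in $\cW^\pm$ or near $Y_0^\pm$, and $w$ is short enough, then the slit cuts a transverse segment of length at most $1$ into at most $C_0$ pieces. This holds both on $X(Z,w)$ and on the closed surfaces $Y^\pm$.

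Apply Lemma~\ref{lem:contract} to $Y_0^\pm$ with $\delta=1/(4C_0^2)$. We obtain small neighborhoods $\cU^\pm$ and a number $R$, which we are free to increase. Since $g_t$ is mixing, for large $R$ there is a unit area surface in $\cW^\pm$ whose image under $g_{-\log R}$ lies in a fixed compact neighborhood of $Y_0^\pm$ inside $\cU^\pm$. Some $u_s$ with $|s|<1$ makes its core vertical. As $g_{-\log R}u_s=u_{s/R^2}g_{-\log R}$, the resulting surface $Y_*^\pm$ lies in $g_{\log R}\,\cU^\pm$ if $R$ is large.

We fix such an $R$. The target for Theorem~\ref{thm:mixing} is any pair of neighborhoods $\cO^\pm$ of $Y_*^\pm$ with compact closure in $\cW^\pm\cap g_{\log R}\,\cU^\pm$.

\subsection{The geometry of a chain}
Take a chain for this target and let $X$ be its surface. Transport its splittings to $X$. We write $X=Y_n^-\cup Y_n^+$ for the $n$th splitting, $w_n$ for its slit, and $\Gamma_n$ for the $n$th twisting annulus. Put
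$$q_n=\prod_{n_0\leq j<n}k_j(\xi_{j+1}),\qquad t_n=\log q_n,$$
with $k_j$ as in Lemma~\ref{lem:mobius}. Then
\begin{equation}\label{eq:q}
q_{n+1}/q_n\asymp b_nS_{n+1}/\ep_n,\qquad t_{n+1}-t_n\sim n^2.
\end{equation}

\begin{prop}\label{prop:geom}
For large $n$ the following hold on $g_{t_n}X$.
\begin{enumerate}
\item $Y_n^\pm$ lies in a fixed compact subset of $\cW^\pm\cap g_{\log R}\,\cU^\pm$.
\item The slit $w_n$ has holonomy $(\ep_n,o(\ep_n))$.
\item The cores $v_\pm$ of the $n$th twist have horizontal components $O(\ep_n/b_n)$, and vertical components within $o(1)$ of $I_\pm$.
\item The slit $w_{n+1}$ has horizontal component $\ep_{n+1}q_n/q_{n+1}$, and vertical component comparable to $b_n$.
\end{enumerate}
Moreover $X$ has bounded crossings along the times $t_n$ and $t_n-\log R$.
\end{prop}

\begin{proof}
Let $X_n^*=u_{-\xi_n}X_n$. By Lemma~\ref{lem:mobius}, the affine map $X_n^*\to X_{n+1}^*$ has derivative $\left(\begin{smallmatrix}k&0\\\beta&1/k\end{smallmatrix}\right)$ with $k=q_{n+1}/q_n$. It takes $w_{n+1}$, whose vertical component is $b_ny$, to $(\ep_{n+1},0)$. So $\beta=-b_ny/\ep_{n+1}$. A line of slope $s$ goes to a line of slope $\beta/k+s/k^2$, and $\beta/k=O(1/S_{n+1})$. By induction, the horizontal direction of $X$ has slope $O(1/S_n)$ on $X_n^*$. Thus $g_{t_n}X$ differs from $X_n^*$ by a lower triangular unipotent matrix that tends to the identity. Also $\xi_n$ is within $\ep_n/b_n$ of the coslope of the twist. Now (1)--(4) follow from Definition~\ref{def:twist}.

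At the times $t_n$ and $t_n-\log R$, a segment of length at most $1$ is a union of at most $C_0$ segments in $Y_n^\pm$. These surfaces lie in compact sets, so crossings are bounded.
\end{proof}

\begin{cor}\label{cor:ergodic}
The vertical flow of $X$ has no saddle connection and is ergodic for area.
\end{cor}

\begin{proof}
By (1) and (2), every saddle connection of $g_{t_n}X$ has length at least $c\ep_n$. A vertical saddle connection would have length $O(e^{-t_n})$, so there is none. Trevi\~no \cite{Tr} proved that the vertical flow of a compact translation surface is ergodic if $\int_0^\infty\operatorname{sys}(g_tX)^2\,dt=\infty$, where $\operatorname{sys}$ is the flat length of the shortest essential closed curve. Here $\operatorname{sys}(g_tX)\geq c\ep_n$ on $[t_n,t_n+1]$, and $\sum\ep_n^2=\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:criterion}}\label{sec:upper}

Suppose that $g_tX$ does not diverge on average, and let $\varphi_t$ lie over $X$. Some limit of the empirical measures of the geodesic is a nonzero finite $g_t$-invariant measure. Choose a recurrent point $Y_0$ in its support. It has no vertical saddle connection, and by Masur's criterion \cite{Ma92} its vertical flow is uniquely ergodic. The geodesic $g_tX$ visits every neighborhood of $Y_0$ with positive upper frequency.

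On $Y_0$ choose a closed embedded square $Q=J\times[0,r]$ that misses the zeroes. There is a closed interval $J'$ in the interior of $J$ that first returns to $J$ as a translate $J'+\beta$ in the interior of $J$, at vertical distance $H$ and without meeting a zero. Let $Q'$ be the rectangle of height $H+r$ over $J'$. It covers each point at most twice. This picture persists near $Y_0$, with slightly different $H$ and $\beta$, and $Q,Q'$ stay a definite distance from the zeroes. Apply Lemma~\ref{lem:contract} with $\delta=\frac12$, taking $\cU$ small enough for this purpose and $R\geq e$.

\begin{lem}\label{lem:bounded}
There are arbitrarily large $t$ with $g_tX\in\cU$ and $N_{e^t}(G^t)\leq C$.
\end{lem}

\begin{proof}
By positive upper frequency there are visits $0\leq s_1<s_2<\cdots$ to $\cU$ with $s_{k+1}-s_k\geq\log R$ and $\liminf s_k/k<\infty$. Put $M_k=N_{e^{s_k}}(G^{s_k})$. Lemmas~\ref{lem:contract} and~\ref{lem:new}, with \eqref{eq:Gt}, give
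$$M_{k+1}\leq\tfrac12M_k+C(s_{k+1}-s_k).$$
Fix $D>\liminf s_k/k$. The sequence $s_k-Dk$ is unbounded below, so it reaches a new minimum at infinitely many indices $n$. For such $n$ we have $s_n-s_k\leq D(n-k)$ for all $k\leq n$. Hence
$$M_n\leq M_1+C\sum_{k<n}2^{k-n}D(n-k),$$
which is bounded.
\end{proof}

Take such a $t$, and pull $Q,Q'$ back from $g_tX$ to $X$. They have widths comparable to $e^{-t}$ and heights comparable to $e^t$. On them $G=G^{t+C}$, because on $g_tX$ they are a definite distance from the zeroes. By Lemmas~\ref{lem:bounded} and~\ref{lem:new}, $|\int_\gamma G|\leq Ce^t$ for the vertical segments $\gamma$ in $Q$ or $Q'$.

Let $E=(J'\times[0,r])\cap K_\delta$. For a small fixed $\delta$ its $\Omega$-measure is at least $c$. For large $t$, the horizontal segment of $Q$ through any point of $E$ lies in $K_{\delta/2}$. Consider a subrectangle of $Q$ or $Q'$ whose top and bottom lie on such segments. Integrate the first estimate of Lemma~\ref{lem:time} across it. The travel times along its two vertical sides differ by at most
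\begin{equation}\label{eq:sides}
Ce^{-t}(e^t+C_{\delta/2})+C\int_X(1+|G|^{1/2})\leq C.
\end{equation}

Use the coordinates of $Q$. For $(x,y)\in J'\times[0,r]$ let $F(x,y)$ be the travel time along $Q'$ from $(x,y)$ to $(x+\beta,y)$. Let $(x,y)$ and $(\bar x,\bar y)$ lie in $E$. Then $F(x,y)-F(\bar x,y)$ is the difference between the travel times along two sides of a subrectangle of $Q'$. Also $F(\bar x,y)-F(\bar x,\bar y)$ is such a difference for the subrectangle of $Q$ with corners $(\bar x,y)$ and $(\bar x+\beta,\bar y)$. By \eqref{eq:sides} there is a number $T$ with $|F-T|\leq C$ on $E$, and $T\to\infty$ with $t$.

For $z\in E$ the point $\varphi_{F(z)}z$ is within $Ce^{-t}$ of $z$. So as $t\to\infty$ the pairs $(z,\varphi_Tz)$, $z\in E$, converge uniformly to the compact set $\{(z,\varphi_sz):z\in M,\ |s|\leq C\}$. Any limit of the distributions of $(z,\varphi_Tz)$ gives this set positive mass. It is null for $\Omega\times\Omega$, so $\varphi_t$ is not mixing.\qed

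\section{Counting twists}\label{sec:count}

In this section we prove Theorem~\ref{thm:count}. Fix a target. Let $\cP$ be the set of $Z=(Y^-,Y^+)$ with both areas within $\delta_0$ of $1$, where $\delta_0$ is small in terms of the target. Lebesgue measure $\vol$ on $\cP$ is finite. Its conditional probability measure $\mu$, given the two areas, is a product of two Masur--Veech measures.

A \emph{loose $n$-pair} of $Z$ is a pair of $a$-cores $v_\pm$ of $Y^\pm$, with vertical components in $[\frac12,10]$ and $|v_-\times v_+|\leq\eta_{n-1}$. Its coslope is that of $v_-+v_+$. Every $n$-twist is a loose $n$-pair. By \eqref{eq:cores}, for large $n$,
\begin{equation}\label{eq:separated}
\text{the coslopes of distinct loose $n$-pairs of $Z$ differ by at least }a/100.
\end{equation}
Let $\cQ_n$ be the set of $Z$ having a loose $n$-pair with coslope in $[0,1]$. By \eqref{eq:B}, the child given by an $n$-twist lies in $\cQ_{n+1}$, with loose pair $Bv_\pm$.

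\begin{lem}\label{lem:regular}
There are $c_1,C_1,\kappa>0$ such that for large $n$, all $Z\in\cP$ outside a set of volume $e^{-\kappa n^2}$ have
\begin{enumerate}
\item at least $L_n=\lceil c_1\eta_nS_n\rceil$ $n$-twists, and
\item at most $C_1\eta_{n-1}S_n$ loose $n$-pairs with coslope in $[-2S_n,2S_n]$.
\end{enumerate}
Also $\mu(\cQ_n)\geq c\eta_n$.
\end{lem}

\begin{proof}
Fix the two areas. The action of $SL_2(\R)$ on the unit area locus of a connected stratum, with marked points allowed, has a spectral gap \cite{AGY}. For tori the representation on functions of mean zero is tempered, and so is its tensor product with any unitary representation. Hence the diagonal action on $L^2(\mu)$ has a spectral gap. It follows that matrix coefficients of smooth vectors decay polynomially along $u_s$ \cite{Ra}.

Fix a smooth probability density on a small symmetric neighborhood $\mathcal D$ of the identity in $SL_2(\R)$. For a measurable set $\cA$, let $f_\cA$ be the convolution of $1_\cA$ with this density. Its derivatives along the group are bounded independently of $\cA$. So there is $\kappa'>0$ such that, for every $\cA$ and every interval $I$,
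\begin{equation}\label{eq:variance}
\int\Big|\frac1{|I|}\int_If_\cA(u_{-s}Z)\,ds-\mu(\cA)\Big|^2d\mu(Z)\leq C|I|^{-\kappa'}.
\end{equation}

Choose neighborhoods $\cN^\pm$ of $Y_*^\pm$ on which the vertical cores persist as $2a$-cores $v_\pm$. Take them and $\mathcal D$ so small that the following holds on $\mathcal D\cdot(\cN^-\times\cN^+)$: the vertical components of $v_\pm$ lie in $I_\pm$, the coslope $\xi$ of $v_-+v_+$ satisfies $|\xi|<\frac12$, and $u_{-\xi}Y^\pm\in\cO^\pm$. Let $\cA$ be the part of $\cN^-\times\cN^+$ where $|v_-\times v_+|\leq\eta_n$.

The measure $\mu$ is invariant under rotating $Y^+$ alone. For $Z$ close enough to $(Y^-_*,Y_*^+)$, the rotations of $Y^+$ that put $Z$ in $\cA$ have measure at least $c\eta_n$. So $\mu(\cA)\geq c\eta_n$, uniformly in the areas if $\delta_0$ is small. Since $u_{1/2}\cA\subset\cQ_n$, this gives the last assertion. If $s\in[S_n+1,2S_n-1]$ and $f_\cA(u_{-s}Z)>0$, then $Z$ has an $n$-twist with coslope within $\frac12$ of $s$. So the number of $n$-twists is at least the integral of $f_\cA(u_{-s}Z)$ over this interval.

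Let $\cA'$ be the set of $Z$ having $a$-cores $v_\pm$ with lengths in $[\frac14,100]$ and $|v_-\times v_+|\leq\eta_{n-1}$. By \eqref{eq:cores} a surface has boundedly many cores of such lengths. Rotating $Y^+$ therefore gives $\mu(\cA')\leq C\eta_{n-1}$. If $s$ is within $1$ of the coslope of a loose $n$-pair of $Z$, then $f_{\cA'}(u_{-s}Z)=1$. By \eqref{eq:separated}, the number in (2) is at most $C\int_{-3S_n}^{3S_n}f_{\cA'}(u_{-s}Z)\,ds$.

By \eqref{eq:variance} and Chebyshev's inequality, (1) and (2) hold outside a set of $\mu$-measure $C\eta_n^{-2}S_n^{-\kappa'}$. Since $\log\eta_n=o(n^2)$, integrating over the areas finishes the proof.
\end{proof}

Call $Z$ \emph{$n$-regular} if (1) and (2) hold. A \emph{root} is a point of $\cQ_{n_0}$ with both areas within $\delta_0/2$ of $1$. The set of roots has volume at least $c\eta_{n_0}$.

From each root we grow a tree, starting at level $n_0$. An $n$-regular vertex at level $n$ has $L_n$ children, given by its $n$-twists of least coslope. The other vertices have no children. An $n$-twist changes areas by at most $1/b_n$, so for large $n_0$ every vertex at level $n$ lies in $\cP\cap\cQ_n$.

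\begin{lem}\label{lem:transport}
For a measurable $\mathcal E\subset\cP$, the integral over all roots of the number of vertices at level $n$ that lie in $\mathcal E$ is at most
$$\vol(\mathcal E)\prod_{n_0\leq j<n}C\eta_{j-1}S_j.$$
\end{lem}

\begin{proof}
By induction and change of variables, it is enough to prove two facts about the passage from level $n$ to level $n+1$. Each branch of the map from parent to child has Jacobian at least $1$. Each $Z'$ arises in at most $C\eta_{n-1}S_n$ ways as the child of an $n$-regular point of $\cQ_n$.

For the first, take $v=v_-+v_+$ as one of the period coordinates. The map $Z\mapsto\hat Z$ preserves volume and fixes $v$. The matrix $B$ depends only on $v$, and acts with determinant $1$ on each of the other periods. On $v$ itself the map \eqref{eq:B} has Jacobian $\ep_n/\ep_{n+1}\geq1$.

For the second, by \eqref{eq:separated} there are boundedly many choices for the loose pair $Bv_\pm$ of $Z'$. Fix one. Reversing the twist determines $BZ$ and $Bw$. Formula \eqref{eq:B} determines $y$ and the fractional part of $x$. Now $B^{-1}$ sends $Bw$ to $(\ep_n,0)$ and $Bv$ to $(x,y)$. So if $Z$ is one regular parent, every other parent has the form $u_sZ$ with $s\in y^{-1}\mathbb Z$ and $|s|\leq S_n$. If $u_sZ\in\cQ_n$, then $-s$ is within $1$ of the coslope of a loose $n$-pair of $Z$. Since $y<7$, property (2) of $Z$ leaves at most $C\eta_{n-1}S_n$ values of $s$.
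\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Descend from a root by choosing children uniformly at random. Each vertex at level $n$ is reached with probability $\prod_{j<n}L_j^{-1}$. By Lemmas~\ref{lem:regular} and~\ref{lem:transport}, the probability of stopping at level $n$, integrated over the roots, is at most
$$e^{-\kappa n^2}\prod_{n_0\leq j<n}\frac{C\eta_{j-1}}{\eta_j}\leq e^{-\kappa n^2}C^n\eta_{n-1}^{-1}\leq e^{-\kappa n^2/2}.$$
For large $n_0$, the sum of these bounds over $n\geq n_0$ is less than the volume of the set of roots. So for a positive measure set of roots, the descent continues forever with positive probability. Fix such a root. Infinite descents are chains, and their coslopes $\xi_{n_0}$ are distributed according to a nonzero measure $\nu$.

Suppose two of these chains first use different twists at level $n$. By \eqref{eq:separated} and Lemma~\ref{lem:mobius}, their values of $\xi_n$ differ by at least $a/200$. So their values of $\xi_{n_0}$ differ by at least
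$$r_n=\frac a{200}\prod_{n_0\leq j<n}c\Big(\frac{\ep_j}{b_jS_{j+1}}\Big)^2=\exp\big(-(\tfrac23+o(1))n^3\big).$$
Let $r_{n+1}\leq r<r_n$. The chains whose coslopes lie in a given interval of length $r$ all pass through one vertex at level $n+1$. The $\nu$-measure of the interval is thus at most
$$\prod_{n_0\leq j\leq n}L_j^{-1}=\exp\big(-(\tfrac13+o(1))n^3\big)=r^{1/2+o(1)}.$$
The mass distribution principle gives the theorem.
\end{proof}

\section{Proof of Theorems~\ref{thm:mixing}, \ref{thm:directions} and \ref{thm:iet}}\label{sec:final}

\subsection{Sketch of proof of Theorem~\ref{thm:mixing}}
Let $X$ be the surface of a chain for the target of Section~\ref{sec:target}, and let $\varphi_t$ lie over $X$. All estimates below are for large $n$. Put
$$G_n=G^{t_n},\qquad\chi_n=\frac{1_{Y_n^+}}{\area(Y_n^+)}-\frac{1_{Y_n^-}}{\area(Y_n^-)},$$
$$A_n=\int_{Y_n^+}G_n,\qquad A_n'=\int_{Y_{n+1}^+}G_n,\qquad m_n=N_{q_n}(G_n-A_n\chi_n).$$
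Thus $A_n$ is the shear carried by the torus at stage $n$, and $-A_n$ is the shear carried by the other piece. The number $m_n$ measures the fluctuation about these mean values.

The $n$th twist adds about $\log b_n\sim n^{7/4}$ to $A_n$, always with the same sign. It also moves a proportion $O(\ep_n)$ of the area between the pieces. Balancing the two effects gives $|A_n|\geq cn^{9/4}$. The fluctuation created during one stage is at most of the order of its duration $n^2$, and older fluctuation is halved at each visit to the target. So $A_n$ dominates, and Proposition~\ref{prop:mix} applies.

\subsection{Proof of Theorem~\ref{thm:mixing}}

\begin{lem}\label{lem:gain}
There are numbers $\theta_n\in[\frac35,1]$ such that
$$A_{n+1}-A_n'=(c_{p_2}-c_{p_1})(2\theta_n-1)\log b_n+O(\log n).$$
\end{lem}

\begin{proof}
The left side is the integral of $G_{n+1}-G_n$ over $Y_{n+1}^+$. The vertical segments of the boxes that meet $w_{n+1}$ have total transverse measure at most $2\ep_{n+1}/q_{n+1}$, and $|G_{n+1}|\leq Cq_{n+1}$. So they contribute $O(1)$. Every other vertical segment of a box lies in the same piece as its top end, which is on a prong.

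We now measure lengths on $g_{t_n}X$. Let $r_p(h)$ be the number of right prongs at $p$ whose point at distance $h$ from $p$ lies in $Y_{n+1}^+$. Define $l_p(h)$ in the same way for the left prongs. The range $\ep_n/2\leq h\leq1$ contributes $O(\log n)$, so
\begin{equation}\label{eq:prongs}
A_{n+1}-A_n'=\sum_pc_p\int_{q_n/q_{n+1}}^{\ep_n/2}\big(l_p(h)-r_p(h)\big)\frac{dh}h+O(\log n).
\end{equation}

By Proposition~\ref{prop:geom}, the annulus $\Gamma_n$ is nearly vertical, of width $(1+o(1))\ep_n$. It has $p_1$ on its left boundary and $p_2$ on its right boundary. In each of $Y_n^\pm$ it is flanked on both sides by flat cylinders of definite width. Outside $\Gamma_n$ the splittings $n$ and $n+1$ agree. Hence for $h\leq\ep_n/2$ we have $l_{p_1}(h)=r_{p_2}(h)=1$, and $l_p(h)=r_p(h)=0$ at every other zero.

The two right prongs at $p_1$ run inside $\Gamma_n$. In the strip of Lemma~\ref{lem:twist} they start at consecutive vertices of $\Lambda$. Each crosses the two new parallelograms alternately, and they begin in different ones. The horizontal width $d_\pm$ of the new parallelogram in $Y_{n+1}^\pm$ is $w_{n+1}\times v_\pm$ divided by the vertical component of $w_{n+1}$. If $y_\pm$ is the vertical component of $v_\pm$, then $w_{n+1}\times v_\pm=(1+o(1))\ep_ny_\pm$. Therefore
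$$d_\pm\asymp\frac{\ep_n}{b_n},\qquad\theta_n:=\frac{d_+}{d_-+d_+}=\frac{y_+}{y_-+y_+}+o(1)\geq\frac35.$$
So $r_{p_1}(h)=1$ for $h<\min(d_-,d_+)$. On $(0,\ep_n/2)$ the function $r_{p_1}$ is periodic, with period $d_-+d_+$ and mean $2\theta_n$. Since $q_n/q_{n+1}<\min(d_-,d_+)$ by \eqref{eq:q}, the integral for $p_1$ in \eqref{eq:prongs} equals $(1-2\theta_n)\log b_n+O(1)$. The same description holds for $l_{p_2}$, so the integral for $p_2$ equals $(2\theta_n-1)\log b_n+O(1)$.
\end{proof}

\begin{lem}\label{lem:recursion}
We have
\begin{align}
|A_n'-A_n|&\leq C\ep_n(|A_n|+m_n),\label{eq:loss}\\
m_{n+1}&\leq\tfrac12m_n+C\ep_n(|A_n|+m_n)+Cn^2.\label{eq:fluct}
\end{align}
\end{lem}

\begin{proof}
Lengths are now measured on $X$. Each of $Y_{n+1}^+\setminus Y_n^+$ and $Y_n^+\setminus Y_{n+1}^+$ is the intersection of an old parallelogram with a new one. It is a union of vertical segments of length at most $Cq_n$ whose lower ends lie on the sides of these parallelograms. By Proposition~\ref{prop:geom} the sides have total horizontal length at most $C\ep_n/q_n$. So $|A_n'-A_n|\leq C\ep_nN_{q_n}(G_n)$, which gives \eqref{eq:loss}.

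Put $F=G_n-A_n'\chi_{n+1}$ and $\ell=q_{n+1}/R$. Let $F^\pm$ be the restriction of $F$ to the closed surface $Y_{n+1}^\pm$. By \eqref{eq:Gt} both restrictions have integral $0$. We estimate the two terms in Lemma~\ref{lem:contract}.

\emph{The variation.} We have $\Var F^\pm\leq\Var G_n+2\int_{w_{n+1}}|G_n|\,|dy|$. Let $r\geq1/q_n$. The horizontal component of $w_{n+1}$ is less than $r$. So, except at its ends, each pass of $w_{n+1}$ through the part $r<|x|\leq2r$ of a box meets the line $y=-r_0$ at a point with $|x|\leq3r$. At time $t_n$ this slit has length $O(b_n)$. By bounded crossings there are at most $Cb_nrq_n$ passes, and each contributes $O(1/r)$. Summing over dyadic $r$ and using \eqref{eq:q},
\begin{equation}\label{eq:var}
\Var F^\pm\leq Cb_nq_nt_n=o(\ell).
\end{equation}

\emph{The averages.} A vertical segment in an old parallelogram cannot join its two $v_\pm$-sides. So every point of $\Gamma_n$ is within vertical distance $Cq_n$ of $w_n$. At time $\log\ell$ the slit $w_n$ has length comparable to $\ep_n\ell/q_n\geq1$. By bounded crossings, a vertical segment of length $\ell+2Cq_n$ meets $w_n$ at most $C\ep_n\ell/q_n$ times. Hence $N_\ell(1_{\Gamma_n})\leq C\ep_n$. Also
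\begin{equation}\label{eq:chi}
|\chi_n-\chi_{n+1}|\leq C(1_{\Gamma_n}+\ep_n).
\end{equation}
Write
$$F=(G_n-A_n\chi_n)+A_n(\chi_n-\chi_{n+1})+(A_n-A_n')\chi_{n+1}.$$
By \eqref{eq:monotone}, \eqref{eq:chi} and \eqref{eq:loss},
$$N_\ell(F)\leq2m_n+C\ep_n(|A_n|+m_n).$$

At time $\log\ell$ the surfaces $Y_{n+1}^\pm$ lie in $\cU^\pm$, and at time $t_{n+1}$ they lie in $\cW^\pm$. The choice of $C_0$ gives
$$N_\ell(F^\pm)\leq C_0N_\ell(F),\qquad N_{q_{n+1}}(F)\leq C_0\max_\pm N_{q_{n+1}}(F^\pm).$$
So Lemma~\ref{lem:contract}, with $\delta=1/(4C_0^2)$, and \eqref{eq:var} yield $N_{q_{n+1}}(F)\leq\frac14N_\ell(F)+o(1)$. Finally,
$$G_{n+1}-A_{n+1}\chi_{n+1}=F+(G_{n+1}-G_n)-(A_{n+1}-A_n')\chi_{n+1}.$$
The last two terms add $O(n^2)$ to $m_{n+1}$, by Lemmas~\ref{lem:new} and~\ref{lem:gain}. This proves \eqref{eq:fluct}.
\end{proof}

\begin{cor}\label{cor:growth}
If $c_{p_1}\neq c_{p_2}$, then $|A_n|\geq cn^{9/4}$ for large $n$, and $m_n=o(|A_n|)$.
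\end{cor}

\begin{proof}
Let $C_2$ be the constant in \eqref{eq:fluct} and put $D_n=m_n-4C_2\ep_n|A_n|$. By Lemma~\ref{lem:gain} and \eqref{eq:loss},
$$|A_{n+1}|\geq|A_n|-C\ep_n(|A_n|+m_n)-Cn^2.$$
Together with \eqref{eq:fluct} this gives
$$D_{n+1}\leq\big(\tfrac12+o(1)\big)m_n-\big(3C_2-o(1)\big)\ep_n|A_n|+Cn^2\leq\tfrac23D_n+Cn^2.$$
So $D_n\leq Cn^2$, that is,
\begin{equation}\label{eq:m}
m_n\leq C\ep_n|A_n|+Cn^2.
\end{equation}

Put $\alpha_n=\operatorname{sign}(c_{p_2}-c_{p_1})\,n^{-9/4}A_n$. Note that $\ep_nn^2=o(\log b_n)$. So Lemma~\ref{lem:gain}, \eqref{eq:loss} and \eqref{eq:m} give constants $c_3,C_3>0$ with
$$\alpha_{n+1}\geq\alpha_n+n^{-1/2}(2c_3-C_3|\alpha_n|)$$
for large $n$. Put $\alpha=c_3/C_3$. The right side is increasing in $\alpha_n$, and it is at least $\alpha_n+c_3n^{-1/2}$ when $|\alpha_n|\leq\alpha$. Since $\sum n^{-1/2}=\infty$, either $\alpha_n<-\alpha$ for all large $n$, or $\alpha_n\geq\alpha$ for all large $n$. This is the first claim, and \eqref{eq:m} then gives the second.
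\end{proof}

We can now check the hypothesis of Proposition~\ref{prop:mix}. For $q_n\leq\ell\leq q_{n+1}$ and $\gamma=\gamma(z,\ell)$, write
$$\int_\gamma G=A_n\int_\gamma\chi_{n+1}+A_n\int_\gamma(\chi_n-\chi_{n+1})+\int_\gamma(G_n-A_n\chi_n)+\int_\gamma(G-G_n).$$
Each of the following estimates holds for all these $\ell$ at once.
\begin{itemize}
\item Outside a set of $z$ of area $O(\ep_n)$, the segment $\gamma(z,q_{n+1})$ misses $w_{n+1}$. Then $\chi_{n+1}$ is constant on $\gamma$, and the first term has absolute value at least $c|A_n|\ell$.
\item By \eqref{eq:chi}, $\int_X|\chi_n-\chi_{n+1}|\leq C\ep_n$. By the maximal ergodic inequality, the second term has absolute value at most $\ep_n^{1/2}|A_n|\ell$ outside a set of area $O(\ep_n^{1/2})$.
\item The third term has absolute value at most $2m_n\ell$, by \eqref{eq:monotone}.
\item Outside a set of area $O(1/n)$, the segment $\gamma(z,q_{n+1})$ misses the parts $|x|\leq1/(nq_{n+1})$ of the boxes. The integral of $|G-G_n|$ over the rest of $X$ is $O(n^2)$. By the maximal inequality, the fourth term has absolute value at most $n^{17/8}\ell$ outside a set of area $O(n^{-1/8})$.
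\end{itemize}
By Corollary~\ref{cor:growth} the first term dominates. So, outside a set whose area tends to $0$,
$$\frac1\ell\Big|\int_{\gamma(z,\ell)}G\Big|\geq cn^{9/4}\qquad\text{for all }\ell\in[q_n,q_{n+1}].$$
For fixed $D$ and large $t$, the interval $[t/D,Dt]$ meets at most two of these ranges. Corollary~\ref{cor:ergodic} and Proposition~\ref{prop:mix} complete the proof.\qed

\subsection{Proof of Theorem~\ref{thm:directions}}
A matrix that preserves the upward vertical direction does not change which flows lie over a surface. Hence $\Mix(AX)=A\Mix(X)$ for $A\in GL_2^+(\R)$.

Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik \cite{AAEKMU} proved that, on any translation surface, the directions whose Teichm\"uller geodesics diverge on average in the stratum form a set of Hausdorff dimension at most $\frac12$. With Theorem~\ref{thm:criterion} this gives the upper bound.

Since the numbers $c_p$ can be prescribed, Theorem~\ref{thm:mixing} shows that the direction of any chain lies in $\Mix(X_{n_0})$. Take the surfaces $X_{n_0}$ provided by Theorem~\ref{thm:count}. Apply to them all matrices near the identity, and all scalings. By Fubini's theorem in the coordinates $(Z,w)$, we obtain a set $\mathcal G\subset\cH$ of positive measure, invariant under scaling. There is a short closed arc $J_0$ such that $\Mix(X)\cap J_0$ has dimension at least $\frac12$ for each $X\in\mathcal G$.

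Given an open arc $J$, choose a conjugate $h_t$ of $g_t$ with its attracting direction in $J$ and its repelling direction outside $J_0$. Then $h_tJ_0\subset J$ for large $t$. By ergodicity, almost every $X$ lies in $h_t\mathcal G$ for arbitrarily large $t$. For such $X$ the set $\Mix(X)\cap J$ has dimension at least $\frac12$. Let $J$ run through a countable basis of arcs.\qed

\subsection{Proof of Theorem~\ref{thm:iet}}
The suspension data $\tau$ of $\pi$ form a nonempty open cone $\mathcal T\subset\R^d$ that does not depend on $\lambda$ \cite{Ve82}. Let $X_{\lambda,\tau}\in\cH$ be the suspension with periods $(\lambda_j,\tau_j)$, with its marked regular points forgotten. In period coordinates the map $(\lambda,\tau)\mapsto X_{\lambda,\tau}$ is linear and onto. We have $X_{\lambda+s\tau,\tau}=u_sX_{\lambda,\tau}$ whenever $\lambda+s\tau\in\R_+^d$. For such $s$,
\begin{equation}\label{eq:lines}
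\lambda+s\tau\in\Mix(\pi)\iff\text{the direction of coslope $-s$ lies in }\Mix(X_{\lambda,\tau}).
\end{equation}

\emph{Lower bound.} Let $U\subset\R_+^d$ be open and nonempty. Choose $\tau$ such that $X_{\lambda,\tau}$ satisfies the second conclusion of Theorem~\ref{thm:directions} for almost every $\lambda$. By \eqref{eq:lines}, a positive measure set of lines parallel to $\tau$ meet $\Mix(\pi)\cap U$ in sets of dimension $\frac12$. By the slicing inequality \cite[Theorem 7.7]{Mat}, a subset of $\R^d$ with this property has dimension at least $d-1+\frac12$.

\emph{Upper bound.} Let $\Delta$ be the Borel set of $\lambda$ such that $g_tX_{\lambda,\tau}$ diverges on average for almost every $\tau\in\mathcal T$. By Theorem~\ref{thm:criterion}, $\Mix(\pi)\subset\Delta$. Suppose that $\dim\Delta>d-1+\beta$ with $\beta>\frac12$. By Frostman's lemma, $\Delta$ carries a compactly supported probability measure $\nu$ of finite $(d-1+\beta)$-energy.

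The Marstrand--Mattila slicing theorem \cite[Theorems 9.7 and 10.7]{Mat} says that, for almost every $\tau$, almost all conditional measures of $\nu$ on lines parallel to $\tau$ have finite $\beta$-energy. By Fubini's theorem we can choose such a $\tau\in\mathcal T$ for which $g_tX_{\lambda,\tau}$ diverges on average for $\nu$-almost every $\lambda$. Then for some $\lambda$, the set of $s$ such that $g_tu_sX_{\lambda,\tau}$ diverges on average has dimension at least $\beta$. This geodesic differs by a bounded family of matrices from the geodesic of $X_{\lambda,\tau}$ in the direction of coslope $-s$. We have contradicted the theorem of \cite{AAEKMU} quoted above. So $\dim\Mix(\pi)\leq d-\frac12$.\qed

\end{document}
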